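\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Ttor}{T_n^{\textnormal{tor}}}
\newcommand{\Ttube}{T_n^{\textnormal{tube}}}
\newcommand{\Tcube}{T_n^{\textnormal{cube}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\width}{width}

\begin{document}

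\title[Fluctuations in FPP on the torus and on general graphs]{Polynomial fluctuations for first-passage percolation on the torus, and a sharp bound for general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In first-passage percolation on the discrete torus $(\ZZ/n\ZZ)^d$, one studies the least weight of a loop that winds once in a given coordinate direction. Whether its variance diverges has been an open problem, even for $d=2$. We prove that in every dimension $d\geq2$ it has fluctuations of order at least $n^{c/d}$, where $c>0$ is an absolute constant. No assumption is made on the limit shape, and the weights may have atoms. The same bound holds for crossing times of the tube and the cube. The method also applies to every graph of bounded degree: if the graph has $N$ vertices, then the passage time between two sets at distance $n$ has fluctuations of order at least $n^{c\log n/\log N}$ whenever this quantity is large. We show that this exponent is optimal up to the constant. In particular, volume alone forces fluctuations to diverge exactly when $\log N=o(\log^2 n)$. The main tool is a Sperner-type inequality for down-sets that nearly factor across every cut.
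\end{abstract}

\maketitle

\section{Introduction}

This paper gives fluctuation lower bounds for first-passage percolation (FPP) on the discrete cube, tube and torus in every dimension, and on arbitrary graphs of bounded degree. Given a graph, let $(t_e)$ be i.i.d.\ nonnegative edge weights with law $F$, and let $r$ be the infimum of the support of $F$. For a walk or a set of edges $\Gamma$, put $T(\Gamma)=\sum_{e\in\Gamma}t_e$, where the edges of a walk are counted with multiplicity. For vertex sets $A$ and $A'$, let $T(A,A')$ be the infimum of $T(\Gamma)$ over paths from $A$ to $A'$.

Fix $d\geq2$. Let $\Tcube$ be the passage time between the faces $\{x_1=0\}$ and $\{x_1=n\}$ in the nearest-neighbor graph on $\{0,\dots,n\}^d$. Let $\Ttube$ be the corresponding time in $\{0,\dots,n\}\times(\ZZ/n\ZZ)^{d-1}$. A closed walk in $(\ZZ/n\ZZ)^d$ has \emph{winding} $z\in\ZZ^d$ if it lifts to a walk in $\ZZ^d$ from some $x$ to $x+nz$. With $\ee_i$ the $i$-th coordinate vector, set
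\[
\Ttor=\inf\{T(\Gamma):\Gamma\text{ is a closed walk in }(\ZZ/n\ZZ)^d\text{ with winding }\ee_1\}.
\]
For $d=2$ these are the three passage times studied by Damron, Houdr\'e and \"Ozdemir \cite{DHO}. We measure their fluctuations as follows.

\begin{definition}
The concentration function of a real random variable $X$ is
\[
\mathcal Q(X,w)=\sup_{a\in\mathbb R}\PP(a\leq X\leq a+w).
\]
\end{definition}

If $m$ is a median of $X$, then $\PP(X\leq m)\geq 1/2$ and $\PP(X\geq m+w)\geq 1/2-\mathcal Q(X,w)$. So $\mathcal Q(X_n,f(n))\to0$ implies that $(X_n)$ has fluctuations of order at least $f(n)$ in the sense of \cite{DHO}.

For point-to-point times on $\ZZ^2$, logarithmic variance lower bounds go back to \cite{NP,PP}; see \cite{BC,DHHX} for fluctuation bounds. These arguments use the fact that edges near a fixed endpoint are likely to lie on the geodesic. On the torus there are no such edges. Benjamini, Kalai and Schramm \cite{BKS} proved a variance upper bound of order $n/\log n$ there for two-valued weights. Divergence of the variance is posed as a problem in \cite[Question~16]{ADH}.

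The closest earlier results are planar and assume that the limit shape is curved in direction $\ee_1$. For exponential weights, \cite{DHO} gives fluctuations of order at least $n^{1/8-\epsilon}$ for the square and the tube. On the torus it gives divergence of the central moments of order greater than $12$, and leaves the variance open. Dembin and Elboim \cite{DE} extended the variance bound for the square to two-valued laws and to absolutely continuous laws with an exponential moment. Both papers use curvature to confine the geodesic to a cylinder of width $k=n^{3/4+\epsilon}$. Such a cylinder yields a variance bound of about $n/k^{d-1}$, so this approach gives nothing when $d\geq3$.

There has been recent progress on the planar limit shape. Strict convexity for exponential weights is announced in \cite{OAI}, and \cite{Sp} reports an unrefereed draft that claims uniform curvature. We use no result of this kind. Our hypothesis is a finite mean together with the usual restriction on the atom at $r$, as in \cite{NP}. Write $p_c$ and $\vec p_c$ for the thresholds of bond percolation and oriented bond percolation on $\ZZ^d$.

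\begin{assumption}\label{ass}
The law $F$ has finite mean. Moreover $F(\{r\})<p_c$ if $r=0$, and $F(\{r\})<\vec p_c$ if $r>0$.
\end{assumption}

This covers every continuous law with finite mean and, when $d=2$, the uniform law on two positive values. Our first result is the following.

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. Let $d\geq2$ and let $F$ satisfy Assumption~\ref{ass}. If $T_n$ is $\Ttor$ or $\Ttube$, then for all large $n$,
\[
\mathcal Q\big(T_n,n^{c_0/d}\big)\leq n^{-c_0/d}.
\]
The same holds for $T_n=\Tcube$ if, in addition, $d=2$ or $F(\{r\})<p_c$.
\end{theorem}

Applying this to the interval centered at the mean answers the question from \cite{ADH} for these laws, in every dimension.

\begin{corollary}
Let $d\geq2$ and let $F$ satisfy Assumption~\ref{ass}. For all large $n$ and all $k>0$,
\[
\EE\left|\Ttor-\EE\Ttor\right|^k\geq 2^{-k-1}n^{c_0k/d}.
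\]
In particular, $\Var\Ttor\geq n^{2c_0/d}/8$.
\end{corollary}

\begin{remark}
The proof gives $c_0=2^{-30}$, and we have not optimized it. For the planar square and tube, this is much smaller than the exponent obtained under curvature in \cite{DHO,DE}.
\end{remark}

The main part of the proof uses only the volume of the graph. It therefore gives a bound that needs no symmetry and no moments.

\begin{theorem}\label{graphs}
Let $c_1=2^{-26}$, let $\Delta\geq3$, and suppose that $F(\{r\})<1/(\Delta-1)$. There is $C=C(F,\Delta)$ such that the following holds. In any connected graph with at most $N$ vertices and degrees at most $\Delta$, any nonempty vertex sets $A,A'$ at graph distance at least $n\geq2$ satisfy
\[
\mathcal Q\big(T(A,A'),1\big)\leq C\,n^{-c_1\log n/\log N}.
\]
\end{theorem}

Some restriction on volume is necessary, since passage times can be tight on graphs of exponential growth \cite{BZ}. The next result shows that the exponent in Thm.~\ref{graphs} has the correct order.

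\begin{theorem}\label{sharp}
Let $F$ be the exponential law with mean $1$. There is an absolute constant $C$ such that for all $n\geq2$ and $N\geq n^{1200}$, some connected graph with at most $N$ vertices and degrees at most $6$ has vertices $x,y$ at distance at least $n$ with
\[
\Var T(x,y)\leq C\,n^{C\log n/\log N}.
\]
\end{theorem}

Thus fluctuations diverge on every sequence of graphs of bounded degree with $\log N=o(\log^2n)$. On the other hand, for each $\epsilon>0$ the variance can stay bounded with $\log N\leq\epsilon\log^2n$. Taking $N=n^d$ shows that an argument based on volume alone cannot improve the order $1/d$ in Thm.~\ref{main}.

The proof of the lower bounds goes as follows. We write each weight as a fair choice between a low and a high value. We then condition on the geodesic and on everything except the choices made along it. These choices are uniform on a down-set $D\subset\{0,1\}^M$, and those that put the passage time in a given short interval form an antichain. This reduction follows the Erd\H os--Rogozin approach to concentration functions \cite{Er,Ro}. The additional structure here is that a piece of a geodesic is determined by its endpoints and the weights. It forces $D$ to fill a polynomial fraction of the product of its two projections, across every cut.

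We show that all antichains in such a set are polynomially small. A large antichain would make it costly, in entropy, to delete many ones from a random element of $D$. We contradict this by building a cheap random deletion one scale at a time. Two cheap deletions can be combined, which doubles their effect. An expensive deletion can usually be located from its output, so placing it at random recovers entropy.

\subsection{Outline of the paper}

In Sec.~\ref{sec:geo} we put paths and loops in a common framework, and show that lattice geodesics regularly use edges whose weights can be lowered. Sec.~\ref{sec:down} is the core of the paper. The random deletion is built in Sec.~\ref{sec:edit}, the antichain bound is proved in Sec.~\ref{sec:anti}, and it is transferred to passage times in Sec.~\ref{sec:transfer}. The three theorems are proved in Sec.~\ref{sec:proofs}. The appendix contains two estimates on log-concave laws that are used for Thm.~\ref{sharp}.

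Throughout, $\log$ and the Shannon entropy $H$ are in base $2$, and $\ln$ is the natural logarithm.

\section{Winding and heavy edges of geodesics}\label{sec:geo}

Consider a finite multigraph $(V,E)$ with labels $\phi:E\to\mathbb G$, where $\mathbb G$ is a finite, possibly trivial, product of copies of $\ZZ/2\ZZ$. The \emph{type} of $S\subset E$ is the pair consisting of its set of odd-degree vertices and $\sum_{e\in S}\phi(e)$. Types add under symmetric difference.

To break ties, let $(u_e)$ be i.i.d.\ uniform on $(0,1)$ and independent of everything else. Order edge sets lexicographically by the vector $(T(S),\sum_{e\in S}u_e)$. Almost surely, distinct sets have distinct second coordinates. Call $S$ \emph{optimal} if it is the least set of its type.

\begin{lemma}\label{lem:opt}
Let $S$ be optimal.
\begin{enumerate}
\item Every subset of $S$ is optimal.
\item $S$ remains optimal if weights on $S$ are lowered or weights off $S$ are raised.
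\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $S'\subset S$ is preceded by a set $S''$ of the same type. The symmetric difference of $S\setminus S'$ and $S''$ has the type of $S$. Its vector is coordinatewise at most the sum of the vectors of $S\setminus S'$ and $S''$, so it precedes $S$. This contradiction proves (1). The changes in (2) do not decrease $T(S'')-T(S)$ for any $S''$.
\end{proof}

To represent $T(A,A')$, we contract each of $A$ and $A'$ to a point, delete loops, and use trivial labels. Let $\gamma$ be the optimal set whose odd-degree vertices are these two points. It contains a path between them, and by optimality it equals that path. So $\gamma$ is a self-avoiding path with $T(\gamma)=T(A,A')$. This covers the cube and the tube.

On the torus we take $\mathbb G=(\ZZ/2\ZZ)^d$. Put $\phi(e)=\ee_i$ if the endpoints of $e$ have $i$-th coordinates $n-1$ and $0$, and give all other edges label $0$. If a closed walk has winding $z$, then the edges it uses an odd number of times form a set of type $(\emptyset,z\bmod 2)$. Let $\gamma$ be the optimal set of type $(\emptyset,\ee_1)$. Then $T(\gamma)\leq\Ttor$.

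Given $\eta>0$, call an edge \emph{heavy} if $t_e\geq r+2\eta$, and \emph{light} otherwise. We use two known results for FPP on $\ZZ^d$ under Assumption~\ref{ass}. First, by \cite[Thms.~5.2 and 6.1]{Ke}, the time constant $\mu=\lim_m\EE T(0,m\ee_1)/m$ is positive, and
\begin{equation}\label{eq:kesten}
\PP\big(T(0,\{z:\|z\|_\infty=m\})\leq0.9\mu m\big)\leq Ce^{-cm}.
\end{equation}
Second, if heavy edges have positive probability, then Jacquet's pattern theorem \cite[Thm.~1.5]{Ja}, applied to a single heavy edge, gives
\begin{equation}\label{eq:jacquet}
\PP(\text{some geodesic from }0\text{ to }z\text{ has no heavy edge})\leq Ce^{-c\|z\|_1}.
\end{equation}

\begin{lemma}\label{lem:torus}
Under Assumption~\ref{ass}, with probability at least $1-Ce^{-cn}$, the optimal set $\gamma$ on the torus is a self-avoiding cycle and $T(\gamma)=\Ttor$.
\end{lemma}
\begin{proof}
Let $n$ be large and $m=\lfloor n/3\rfloor$. Boxes of radius $m$ embed in the torus. By \eqref{eq:kesten} and a union bound, outside an event of exponentially small probability, every walk from the center of such a box to its boundary takes time at least $0.9\mu m$. A closed walk with winding $z$ contains $3\|z\|_\infty$ successive walks of this kind. Its time is therefore at least $0.8\mu n\|z\|_\infty$.

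For an upper bound, fix $m_0\leq R$ so that the passage time from $0$ to $m_0\ee_1$ inside $[-R,R]^d$ has mean at most $1.2\mu m_0$. Concatenate $\lfloor n/m_0\rfloor$ minimizers for translates of this problem, and add fewer than $m_0$ straight edges. This gives a closed walk of winding $\ee_1$ that stays within $\ell^\infty$-distance $R$ of a coordinate circle and has mean time at most $1.3\mu n$. Its time exceeds $1.5\mu n$ with probability at most $13/15$. There are $\lfloor n/(2R+1)\rfloor$ disjoint neighborhoods of such circles, so $\PP(\Ttor>1.5\mu n)\leq e^{-cn}$.

Suppose both bounds hold. The set $\gamma$ is an edge-disjoint union of self-avoiding cycles. None has winding zero, since such a cycle could be deleted. As $T(\gamma)\leq1.5\mu n$, there is only one cycle, and its winding $z$ has $\|z\|_\infty=1$. Since $z\equiv\ee_1\pmod 2$, we get $z=\pm\ee_1$. Hence $\Ttor\leq T(\gamma)$.
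\end{proof}

A \emph{$k$-marked family} is a deterministic collection $\Pi$ of self-avoiding paths or cycles that have the type of $\gamma$. Each $\pi\in\Pi$ comes with one fixed listing of its edges in order of traversal, and with an interval $I(\pi)$ of $k$ consecutive edges in that listing.

\begin{proposition}\label{prop:heavy}
In each case of Thm.~\ref{main} there is $\eta>0$ such that the following holds for large $n$. Let $k=\lfloor\sqrt n\rfloor$ and $\ell_0=\lceil(\log n)^{2d}\rceil$. There is a $k$-marked family $\Pi$ with
\begin{gather}
\PP\big(\gamma\notin\Pi\text{ or }T(\gamma)\neq T_n\big)\leq6n^{-1/2},\label{eq:inPi}\\
\PP\big(\gamma\in\Pi\text{ and }I(\gamma)\text{ contains }\ell_0\text{ consecutive light edges}\big)\leq n^{-2}.\label{eq:light}
\end{gather}
\end{proposition}
\begin{proof}
Except for the planar square, let $\Pi$ consist of all self-avoiding paths or cycles of the right type, marked arbitrarily. They all have at least $n$ edges. Then \eqref{eq:inPi} is either trivial or follows from Lem.~\ref{lem:torus}.

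For the square, let $\Pi$ consist of the crossings that have $k$ consecutive edges at distance more than $k$ from the top and bottom sides, and mark such a run of edges. If $\gamma\notin\Pi$, then $\gamma$ lies in $[0,n]\times[0,2k]$ or in $[0,n]\times[n-2k,n]$. Each of these strips is one of $\lfloor(n+1)/(2k+1)\rfloor$ disjoint translates in the square. By symmetry, the least of their crossings is equally likely to lie in each translate. This proves \eqref{eq:inPi}.

We turn to \eqref{eq:light}. A self-avoiding path in $\ZZ^d$ with $\ell_0$ edges reaches $\ell^\infty$-distance at least $(\log n)^2/3$ from its start. For the cube with $F(\{r\})<p_c$, choose $\eta$ so that light edges are subcritical. Then \eqref{eq:light} follows from exponential decay of the cluster radius \cite[Thm.~5.4]{Gr}.

In the other cases, choose $\eta$ so that heavy edges have positive probability. Extend the tube or square infinitely in direction $\ee_1$, with independent weights. Subpaths of $\gamma$ are still fastest in the extended graph, because any walk joining the two faces contains a crossing that stays between them. On the torus, two paths with the same endpoints in a box of radius $k$ have the same type, so Lem.~\ref{lem:opt} applies to them. Hence, on the event in \eqref{eq:light}, some vertex $x$ is the start of a light self-avoiding path with $\ell_0$ edges that is fastest between its endpoints within the box of radius $k$ about $x$.

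This box is a copy of a box in $\ZZ^d$, so we may estimate the probability there. The path takes time at most $(r+2\eta)\ell_0<0.9\mu k$. By \eqref{eq:kesten}, it is a geodesic of $\ZZ^d$ except with probability $Ce^{-ck}$. Summing \eqref{eq:jacquet} over $\|z\|_\infty\geq(\log n)^2/3$ then bounds the probability for a fixed $x$ by $Ce^{-c(\log n)^2}$. A union bound over $x$ finishes the proof.
\end{proof}

\section{Anticoncentration for down-sets}\label{sec:down}

For $x\in\{0,1\}^M$ and a set of coordinates $I$, write $x_I$ for the restriction of $x$ to $I$, and put $x_{\leq v}=(x_1,\dots,x_v)$. A \emph{down-set} is a set $D\subset\{0,1\}^M$ that is closed under changing ones to zeros. An \emph{antichain} is a set in which no two distinct elements are comparable in the coordinatewise order.

\subsection{Entropy cost of local edits}\label{sec:edit}

Let $Y$ be a random vector in $\{0,1\}^M$, and write $Q(y_{\leq v})=\PP(Y_{\leq v}=y_{\leq v})$. Put $L=2^8$, and let $R$ be an interval of $L^K\ell$ coordinates, where $K,\ell\geq1$ are integers. For $0\leq k\leq K$, partition $R$ into intervals of length $L^k\ell$, called \emph{blocks} of level $k$. Blocks of level $0$ are called \emph{leaves}. Every other block has $L$ children.

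For $\Lambda>0$, we say that $Y$ is \emph{$\Lambda$-flat} on $R$ if there are constants $(\lambda_v)$ such that
\[
\Phi(v):=\log Q(Y_{\leq v})-\lambda_v
\]
satisfies $\PP(0\leq\Phi(v)\leq\Lambda\text{ for all }v\in R)\geq15/16$.

Let $B$ be a block with right endpoint $b$. An \emph{edit} in $B$ is a random vector $Z\in\{0,1\}^M$ that equals $Y$ off $B$, and for which $Z_B$ is a function of $Y_{\leq b}$ and an auxiliary variable $\xi$ independent of $Y$. Its cost is
\[
\cost(Z)=H(Y_{\leq b})-H(Z_{\leq b}).
\]
Let $\nu(z_{\leq v})=\PP(Z_{\leq v}=z_{\leq v})$, and define
\[
\iota(v)=\log\frac{\nu(Z_{\leq v})}{Q(Y_{\leq v})}\qquad\text{for }v\geq b.
\]
The process $2^{\iota(v)}$ is a supermartingale for the filtration $\sigma(\xi,Y_{\leq v})$. Indeed, $Z_{v+1}=Y_{v+1}$, so the ratio of consecutive terms is $\nu(Y_{v+1}\mid Z_{\leq v})/Q(Y_{v+1}\mid Y_{\leq v})$, whose conditional mean is at most $1$. By Jensen's inequality,
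\begin{equation}\label{eq:mono}
H(Y_{\leq v})-H(Z_{\leq v})=\EE\iota(v)\leq\cost(Z)\qquad\text{for }v\geq b.
\end{equation}

\begin{proposition}\label{prop:edit}
Let $Y$ be $\Lambda$-flat on $R$, and put $\Theta=2^{12}\Lambda/K+40$. Suppose that each leaf $B$ has an edit $Z^B$ of cost at most $C_0$, and that their auxiliary variables are independent of each other and of $Y$. Then there is a random set $\mathcal U$ of leaves, with $1\leq|\mathcal U|\leq2^K$, such that the vector $Z$ that equals $Z^B$ on each $B\in\mathcal U$ and equals $Y$ elsewhere satisfies
\[
\Theta\,\EE\log|\mathcal U|\geq H(Y)-H(Z)+2K-C_0.
\]
\end{proposition}
\begin{proof}
Let $h=8L\Lambda/K$, so that $\Theta=2h+40$. By induction on the level, we construct in each block $B$ an edit $Z^B$ that applies the given edits on a random set of $s_B\geq1$ leaves of $B$. Disjoint blocks will use independent auxiliary variables. We track the quantity
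\[
\Psi(B)=\Theta\,\EE\log s_B-\cost(Z^B).
\]
For a leaf, $s_B=1$ and $\Psi(B)\geq-C_0$.

\smallskip
\emph{Step 1: few blocks are rough.} Put $\Phi^*(B)=\max_{v\in B}\Phi(v)$. Call a block \emph{rough} if the values of $\Phi^*$ on two of its children differ by more than $h$. We use a telescoping argument in the style of Dekking and Host \cite{DH}. The value $\Phi^*(B)$ is at least the average of $\Phi^*$ over the children of $B$, and exceeds it by at least $h/L$ if $B$ is rough. Let $\rho_k$ be the fraction of level-$k$ blocks that are rough. On the event in the definition of flatness, summing over levels gives $\sum_{k=1}^K\rho_k\leq L\Lambda/h=K/8$. Therefore
\begin{equation}\label{eq:rough}
\EE\sum_{k=1}^K\rho_k\leq\frac K8+\frac K{16}.
\end{equation}

\smallskip
\emph{Step 2: the construction.} Let $B$ have children $B_j=(b_{j-1},b_j]$ for $1\leq j\leq L$, and put $b=b_L$. Write $Z^j,s_j,\xi_j,\nu_j,\iota_j$ for the objects attached to $B_j$. Put
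\[
b_j^+=b_{\min\{j+1,L\}},\qquad\kappa_j=\iota_j(b_j^+).
\]
Call $j$ \emph{cheap} if $\kappa_j\leq2h+32$, and let $q$ be the random fraction of indices that are cheap.

A \emph{mode} is a singleton $\{j\}$ or a pair $\{j,j'\}$ with $|j-j'|\geq2$. For a mode $\sigma$, let $Z^\sigma$ equal $Z^j$ on $B_j$ for $j\in\sigma$ and equal $Y$ elsewhere. Put $\kappa_\sigma=\sum_{j\in\sigma}\kappa_j$.

Take new independent indices $J,J'$, uniform on $\{1,\dots,L\}$. Let $\mathsf M$ be the event that $|J-J'|\geq2$ and both indices are cheap. Set $\tau=\{J,J'\}$ on $\mathsf M$, and $\tau=\{J\}$ otherwise. Define $Z^B=Z^\tau$ and $s_B=\sum_{j\in\tau}s_j$. This choice depends on $Y$ only through $Y_{\leq b}$, so $Z^B$ is an edit in $B$.

The event $\mathsf M$ is symmetric in $J$ and $J'$, and $\log(s_J+s_{J'})\geq1+\frac12(\log s_J+\log s_{J'})$. Hence
\begin{equation}\label{eq:size}
\EE\log s_B\geq\frac1L\sum_j\EE\log s_j+\PP(\mathsf M).
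\end{equation}
Since $\PP(|J-J'|\leq1)\leq3/L$, we also have
\begin{equation}\label{eq:merge}
\PP(\mathsf M)\geq\EE q^2-\frac3L.
\end{equation}

\smallskip
\emph{Step 3: an expensive edit can be located.} For $z\in\{0,1\}^b$, let $\hat\jmath(z)$ be the least $j\in\{2,\dots,L-1\}$ such that
\begin{equation}\label{eq:alarm}
\max_{v\in B_{j+1}}\big(\log\nu_j(z_{\leq v})-\lambda_v\big)>\max_{v\in B_1}\big(\log Q(z_{\leq v})-\lambda_v\big)+h+16.
\end{equation}
Put $\hat\jmath(z)=1$ if there is no such $j$. Let $\mathsf D$ be the event that $\tau=\{J\}$ and $J-\hat\jmath(Z^B_{\leq b})\in\{0,1\}$. We claim that
\begin{equation}\label{eq:detect}
\PP(\mathsf D)\geq\EE(1-q)-\frac4L-\PP(B\text{ is rough}).
\end{equation}

Suppose that $J$ is not cheap, that $2\leq J\leq L-1$, that $B$ is not rough, and that
\begin{enumerate}
\item[(i)] $\nu_j(Y_{\leq v})\leq2^{16}Q(Y_{\leq v})$ for all $j$ and $v$;
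\item[(ii)] $\iota_J(v)>2h+16$ for all $v\in B_{J+1}$.
\end{enumerate}
Then $Z^B=Z^J$, and this vector agrees with $Y$ up to $b_{J-1}$. For $z=Z^B_{\leq b}$, the right side of \eqref{eq:alarm} is therefore $\Phi^*(B_1)+h+16$. If $j\leq J-2$, then by (i) the left side is at most $\Phi^*(B_{j+1})+16$, so \eqref{eq:alarm} fails. If $j=J$, then by (ii) the left side is
\[
\max_{v\in B_{J+1}}\big(\iota_J(v)+\Phi(v)\big)>\Phi^*(B_{J+1})+2h+16,
\]
so \eqref{eq:alarm} holds. Thus $\hat\jmath(z)\in\{J-1,J\}$, and $\mathsf D$ occurs.

It remains to bound the exceptional probabilities. Each process $\nu_j(Y_{\leq v})/Q(Y_{\leq v})$ is a nonnegative supermartingale started at $1$. So (i) fails with probability at most $2^{-16}L=1/L$. Next, fix $j<L$ and stop at the first $v\in B_{j+1}$ with $\iota_j(v)\leq2h+16$. Given that such a $v$ exists, the supermartingale $2^{\iota_j}$ exceeds $2^{2h+32}$ at time $b_j^+$ with probability at most $2^{-16}$. So the probability that $J<L$ is not cheap and (ii) fails is at most $2^{-16}$. Finally, $\PP(J\in\{1,L\})=2/L$. This proves \eqref{eq:detect}.

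\smallskip
\emph{Step 4: the cost of the new edit.} We first show that for every mode $\sigma$ and every $z\in\{0,1\}^b$,
\begin{equation}\label{eq:seq}
\EE\left[\frac{\one\{Z^\sigma_{\leq b}=z\}}{2^{\kappa_\sigma}Q(Y_{\leq b})}\right]\leq1.
\end{equation}
The intervals $(b_{j-1},b_j^+]$ for $j\in\sigma$ are disjoint. Together with the complementary intervals they partition $[1,b]$. For an interval $I$ of this partition, let $Q_I$ be the conditional law of $Z_I^\sigma$ given the coordinates of $Y$ before $I$. Since $Z^j$ agrees with $Y$ before $B_j$, the chain rule gives
\[
2^{\kappa_\sigma}Q(Y_{\leq b})=\prod_IQ_I(Z_I^\sigma).
\]
Let $\mathcal G_I$ be generated by the coordinates of $Y$ before $I$ and by those $\xi_j$ for which $B_j$ lies before $I$. By independence, $Q_I$ is also the conditional law of $Z^\sigma_I$ given $\mathcal G_I$. Thus $\one\{Z_I^\sigma=z_I\}/Q_I(Z_I^\sigma)$ has conditional mean at most $1$ given $\mathcal G_I$. The corresponding factors for earlier intervals are $\mathcal G_I$-measurable. Integrating out the factors from right to left proves \eqref{eq:seq}.

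Say that a singleton mode is \emph{proposed} if it equals $\{J\}$, and that a pair is proposed if it equals $\{J,J'\}$. Let $p_\sigma$ be the probability that $\sigma$ is proposed. Then $\sum_\sigma p_\sigma\leq2$, so the numbers
\[
\omega(\sigma,z)=\frac14\Big(p_\sigma+\one\big\{\sigma=\{\hat\jmath(z)\}\text{ or }\sigma=\{\hat\jmath(z)+1\}\big\}\Big)
\]
satisfy $\sum_\sigma\omega(\sigma,z)\leq1$. The mode $\tau$ is always proposed, and proposals are independent of $Y$ and the $\xi_j$. Writing $\nu$ for the law of $Z^B$, we get from \eqref{eq:seq} that
\begin{align*}
\EE\left[\frac{\nu(Z^B_{\leq b})\,\omega(\tau,Z^B_{\leq b})}{p_\tau2^{\kappa_\tau}Q(Y_{\leq b})}\right]
&\leq\sum_\sigma\EE\left[\frac{\nu(Z^\sigma_{\leq b})\,\omega(\sigma,Z^\sigma_{\leq b})}{2^{\kappa_\sigma}Q(Y_{\leq b})}\right]\\
&\leq\sum_\sigma\sum_z\nu(z)\,\omega(\sigma,z)\leq1.
\end{align*}
The ratio $p_\tau/\omega(\tau,Z^B_{\leq b})$ is always at most $4$, and on $\mathsf D$ it is at most $4/L$. Jensen's inequality now gives
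\[
\cost(Z^B)\leq\EE\kappa_\tau+2-8\PP(\mathsf D).
\]
We have $\kappa_\tau\leq\kappa_J+(2h+32)\one_{\mathsf M}$, and $\EE\kappa_j\leq\cost(Z^j)$ by \eqref{eq:mono}. Hence
\begin{equation}\label{eq:cost}
\cost(Z^B)\leq\frac1L\sum_j\cost(Z^j)+(2h+32)\PP(\mathsf M)+2-8\PP(\mathsf D).
\end{equation}

\smallskip
\emph{Step 5: summing over levels.} Combine \eqref{eq:size}, \eqref{eq:merge}, \eqref{eq:detect} and \eqref{eq:cost}. Since $1-q+q^2\geq3/4$,
\begin{align*}
\Psi(B)-\frac1L\sum_j\Psi(B_j)&\geq8\PP(\mathsf M)+8\PP(\mathsf D)-2\\
&\geq4-\frac{56}L-8\PP(B\text{ is rough})\geq\frac72-8\PP(B\text{ is rough}).
\end{align*}
Average over each level and sum over levels. By \eqref{eq:rough},
\[
\Psi(R)\geq-C_0+\frac72K-\frac32K=2K-C_0.
\]
Take $Z=Z^R$, and let $\mathcal U$ be the set of leaves it uses. Modes have at most two elements, so $|\mathcal U|\leq2^K$. The proposition follows from \eqref{eq:mono} with $v=M$.
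\end{proof}

\subsection{The antichain bound}\label{sec:anti}

For $X\subset\{0,1\}^M$, the \emph{shadow} $\partial X$ is the set of vectors obtained from an element of $X$ by changing a single one to zero. The next lemma is a version of Pl\"unnecke's inequality for shadows. Its proof adapts Petridis's argument for sumsets \cite{Pe}.

\begin{lemma}\label{lem:shadow}
Let $D$ be a down-set containing an antichain of size $p|D|>0$. There is a down-set $X\subset D$ with $|X|\geq p|D|/2$ and
\[
|\partial^jX|\leq(1-p/2)^j|X|\qquad\text{for all }j\geq0.
\]
\end{lemma}
\begin{proof}
Put $\alpha=1-p/2$, and define $f(S)=|\partial S|-\alpha|S|$ for $S\subset\{0,1\}^M$. Among the subsets of $D$ that minimize $f$, let $X$ be one of largest size. If $D_0$ is the down-set generated by the antichain, then $\partial D_0$ is contained in $D_0$ and misses the antichain. Thus
\[
f(X)\leq f(D_0)\leq(1-\alpha)|D_0|-p|D|\leq-p|D|/2,
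\]
and so $|X|\geq p|D|/2$.

For a set of coordinates $U$, let $X_U=\{x-\one_U:x\in X,\ x\geq\one_U\}$. We claim that
\begin{equation}\label{eq:petridis}
f(S\cup X_U)\leq f(S)\qquad\text{for every }S\subset\{0,1\}^M.
\end{equation}
Let $X'=\{x\in X:x\geq\one_U,\ x-\one_U\notin S\}$, so that $|S\cup X_U|=|S|+|X'|$. If $y\in\partial(S\cup X_U)\setminus\partial S$, then $y+\one_U\in\partial X$. Suppose that $y+\one_U$ were in the shadow of some $x'\in X\setminus X'$. Then $x'\geq\one_U$, so $x'-\one_U\in S$, and hence $y\in\partial S$, a contradiction. Therefore
\[
|\partial(S\cup X_U)|-|\partial S|\leq|\partial X|-|\partial(X\setminus X')|\leq\alpha|X'|,
\]
where the last step uses $f(X)\leq f(X\setminus X')$. This proves \eqref{eq:petridis}.

Take $S=X$ and $|U|=1$. Since $X\cup X_U\subset D$, the choice of $X$ forces $X_U\subset X$. So $X$ is a down-set. Next, start from $S=\emptyset$ and add the sets $X_U$ with $|U|=j$ one at a time. This gives $f(\partial^jX)\leq0$, which says that $|\partial^{j+1}X|\leq\alpha|\partial^jX|$.
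\end{proof}

For nonempty $D\subset\{0,1\}^M$, let $D_{\leq v}$ and $D_{>v}$ be its projections to the first $v$ and the last $M-v$ coordinates. Define
\[
\width(D)=\max_{1\leq v<M}\frac{|D_{\leq v}|\,|D_{>v}|}{|D|}.
\]

\begin{theorem}\label{thm:anti}
Let $n\geq2$ and $1\leq\ell\leq\sqrt n$ be integers. Let $W\geq n$ and $\delta\in(0,1]$ satisfy $\delta\ell\geq\log W$. Let $D\subset\{0,1\}^M$ be a nonempty down-set with $\width(D)\leq W$, and let $I$ be an interval of $n$ coordinates. Suppose that all but at most $|D|/n$ elements of $D$ have at least $\delta\ell$ ones among every $\ell$ consecutive coordinates of $I$. Then every antichain $\mathcal A\subset D$ satisfies
\[
\frac{|\mathcal A|}{|D|}\leq\frac{2^{27}}\delta\,n^{-2^{-23}\log n/\log W}.
\]
\end{theorem}
\begin{proof}
Let $p=|\mathcal A|/|D|$. We may assume that $n\geq2^{16}$ and $p\geq n^{-1/2}$, since otherwise the bound is immediate. Take $X$ from Lem.~\ref{lem:shadow}, and let $Y$ be uniform on $X$. Put $K=\lfloor(\log n)/16\rfloor\geq(\log n)/32$. Then $L^K\ell\leq n$, so we can choose $R\subset I$.

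We first check flatness. For every $v$,
\[
Q(Y_{\leq v})\leq\frac{|D_{>v}|}{|X|}\leq\frac{2W}{p|D_{\leq v}|}
\qquad\text{and}\qquad
\PP\left(Q(Y_{\leq v})<\frac1{16n|D_{\leq v}|}\right)\leq\frac1{16n}.
\]
Since $|R|\leq n$ and $32nW/p\leq W^3$, the vector $Y$ is $\Lambda$-flat on $R$ with $\Lambda=3\log W$. Let $m=\lceil\log W/\log n\rceil$. Then $m\leq\delta\ell$, and the constant $\Theta$ of Prop.~\ref{prop:edit} satisfies
\begin{equation}\label{eq:Theta}
m\leq\Theta\leq2^{19}\frac{\log W}{\log n}\leq2^{19}m.
\end{equation}

In a leaf $B$ with right endpoint $b$, use the following edit. If $Y_B$ has at least $\delta\ell$ ones, change a uniformly chosen set of $m$ of them to zeros. Otherwise do nothing. The cost equals $H(Y_{\leq b}\mid Z^B_{\leq b})-H(Z^B_{\leq b}\mid Y_{\leq b})$. Spending one bit to record which case occurred, we bound it by
\[
1+\log\binom\ell m-\log\binom{\lceil\delta\ell\rceil}m\leq1+m\log\frac e\delta\leq\Theta\log\frac8\delta.
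\]

Let $\mathcal U$ and $Z$ be given by Prop.~\ref{prop:edit}. Since $X$ is a down-set, $Z\in X$. Hence $\mathcal E:=H(Y)-H(Z)$ is nonnegative, and it is the relative entropy of the law of $Z$ with respect to that of $Y$. The proposition gives
\begin{equation}\label{eq:zeta}
\zeta:=\EE\log|\mathcal U|\geq\frac{\mathcal E+2K}\Theta-\log\frac8\delta.
\end{equation}

Let $\mathsf G$ be the event that $Y$ has at least $\delta\ell$ ones in every leaf. Then $\PP(\mathsf G^c)\leq|D|/(n|X|)\leq2/\sqrt n$. As $0\leq\log|\mathcal U|\leq K$, it follows that $\EE[\log|\mathcal U|\mid\mathsf G]\geq\zeta-1$. On $\mathsf G$, exactly $m|\mathcal U|$ ones are deleted. By Jensen's inequality,
\[
\EE\|Y-Z\|_1\geq m\,\PP(\mathsf G)\,2^{\zeta-1}\geq m2^{\zeta-2}.
\]

For $x\in X$, let $\operatorname{depth}(x)=\max\{j:x\in\partial^jX\}$. Then $\operatorname{depth}(Z)\geq\|Y-Z\|_1$. The sets $\partial^jX$ decrease with $j$, so Lem.~\ref{lem:shadow} gives $\PP(\operatorname{depth}(Y)\geq j)\leq e^{-pj/2}$. Comparison with an exponential variable of rate $p/2$ shows that $\EE\,2^{p\operatorname{depth}(Y)/4}\leq2$. The variational inequality for relative entropy then yields
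\[
\frac p4\,m2^{\zeta-2}\leq\frac p4\,\EE\operatorname{depth}(Z)\leq\mathcal E+1.
\]
Using \eqref{eq:zeta}, the bound $(\mathcal E+1)2^{-\mathcal E/\Theta}\leq\Theta+1$, and \eqref{eq:Theta}, we obtain
\[
p\leq\frac{2^7}\delta\cdot\frac{(\mathcal E+1)2^{-\mathcal E/\Theta}}m\cdot2^{-2K/\Theta}\leq\frac{2^{27}}\delta\,2^{-2K/\Theta}.
\]
Since $2K/\Theta\geq2^{-23}(\log n)^2/\log W$, this proves the theorem.
\end{proof}

\subsection{Fluctuation bounds for optimal sets}\label{sec:transfer}

We return to a labeled multigraph as in Sec.~\ref{sec:geo}, and let $\gamma$ be the optimal set of a fixed type. Fix $\eta>0$, and put $\theta=F([r,r+\eta])>0$. Recall that $c_1=2^{-26}$.

\begin{proposition}\label{prop:transfer}
Let $N\geq|V|\,|\mathbb G|$ and $2\leq n\leq N$, and let $\Pi$ be an $n$-marked family. Suppose that the integer $\ell\leq\sqrt n$ and $\delta\in(0,1]$ satisfy $\theta\delta\ell\geq24\log N$. Let $\mathsf B$ be the event that $\gamma\in\Pi$ and some $\ell$ consecutive edges of $I(\gamma)$ include fewer than $\delta\ell$ heavy edges. Then
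\[
\mathcal Q\big(T(\gamma),\eta/2\big)\leq\PP(\gamma\notin\Pi)+n\PP(\mathsf B)+\frac2N+\frac{2^{28}}{\theta\delta}\,n^{-c_1\log n/\log N}.
\]
\end{proposition}
\begin{proof}
Let $(t_e')$ be an independent copy of $(t_e)$. If $|t_e-t_e'|\geq\eta$, put $a_e=\min\{t_e,t_e'\}$ and $b_e=|t_e-t_e'|$. Otherwise put $a_e=t_e$ and $b_e=0$. With $x_e=\one\{t_e-t_e'\geq\eta\}$, we have
\[
t_e=a_e+b_ex_e.
\]
Given all the pairs $(a_e,b_e)$, the variables $x_e$ are independent. They are fair bits when $b_e>0$, and they vanish when $b_e=0$.

Fix $\pi\in\Pi$ with edges $e_1,\dots,e_M$. Let $\mathcal F_\pi$ be generated by all the triples $(a_e,b_e,u_e)$ and by $(x_e)_{e\notin\pi}$. Given $\mathcal F_\pi$, the vector $x_\pi=(x_{e_1},\dots,x_{e_M})$ is uniform on
\[
\Omega_\pi=\{y\in\{0,1\}^M:y_i=0\text{ whenever }b_{e_i}=0\}.
\]
Let $D^\pi$ be the set of $y\in\Omega_\pi$ such that $\pi$ is optimal when $x_\pi=y$. It is $\mathcal F_\pi$-measurable, and it is a down-set by Lem.~\ref{lem:opt}. Since $\{\gamma=\pi\}=\{x_\pi\in D^\pi\}$, the vector $x_\pi$ is uniform on $D^\pi$ given $\mathcal F_\pi$ and $\gamma=\pi$.

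We now bound the width. For $1\leq v<M$, split $\pi$ into the arcs $\{e_1,\dots,e_v\}$ and $\{e_{v+1},\dots,e_M\}$. If $y_{\leq v}\in D^\pi_{\leq v}$, then $(y_{\leq v},0,\dots,0)\in D^\pi$. By Lem.~\ref{lem:opt}, the first arc is optimal in this configuration, and it stays optimal when the remaining coordinates are raised. The same reasoning applies to the second arc. So both arcs are optimal whenever $x_\pi\in D^\pi_{\leq v}\times D^\pi_{>v}$. It follows that
\[
\EE\left[\one\{\gamma=\pi\}\frac{|D^\pi_{\leq v}|\,|D^\pi_{>v}|}{|D^\pi|}\right]=\EE\,\frac{|D^\pi_{\leq v}|\,|D^\pi_{>v}|}{|\Omega_\pi|}\leq\PP(\text{both arcs are optimal}).
\]
Paths have at most $|V|^2|\mathbb G|\leq N^2$ types, so at most $N^2$ paths are optimal in any configuration. Also, the two arcs determine $(\pi,v)$. Summing over $(\pi,v)$ gives $\EE[\width(D^\gamma);\gamma\in\Pi]\leq N^4$, and hence
\begin{equation}\label{eq:width}
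\PP\big(\gamma\in\Pi,\ \width(D^\gamma)>N^5\big)\leq\frac1N.
\end{equation}

Next, let $\beta_\pi$ be the fraction of elements of $D^\pi$ that have fewer than $\theta\delta\ell/2$ ones among some $\ell$ consecutive coordinates of $I(\pi)$. Condition on all the $(t_e,u_e)$, which determine $\gamma$. The $x_e$ are then independent, and each heavy edge has $x_e=1$ with probability at least $\theta$. By Chernoff's bound,
\[
\EE[\beta_\gamma;\gamma\in\Pi]\leq\PP(\mathsf B)+ne^{-\theta\delta\ell/8}\leq\PP(\mathsf B)+N^{-2}.
\]
Therefore
\begin{equation}\label{eq:beta}
\PP(\gamma\in\Pi,\ \beta_\gamma>1/n)\leq n\PP(\mathsf B)+\frac1N.
\end{equation}

Finally, fix $a\in\mathbb R$. Changing a zero to a one within $\Omega_\pi$ increases $T(\pi)$ by at least $\eta$. So the elements of $D^\pi$ for which $a\leq T(\pi)\leq a+\eta/2$ form an antichain. When $\width(D^\pi)\leq N^5$ and $\beta_\pi\leq1/n$, Thm.~\ref{thm:anti} applies with $W=N^5$ and with $\theta\delta/2$ in place of $\delta$. It bounds the conditional probability of this antichain, given $\mathcal F_\pi$ and $\gamma=\pi$, by the last term in the statement. Sum over $\pi$, and add the probabilities in \eqref{eq:width} and \eqref{eq:beta} and that of $\{\gamma\notin\Pi\}$.
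\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\subsection{Proof of Thm.~\ref{main}}

Take $\eta,k,\ell_0$ and $\Pi$ from Prop.~\ref{prop:heavy}. Apply Prop.~\ref{prop:transfer} with $k$ in place of $n$, and with
\[
N=(2n)^d,\qquad\ell=\ell_0\lceil(\log n)^2\rceil,\qquad\delta=1/\ell_0.
\]
Its hypotheses hold for large $n$. On $\mathsf B$, the interval $I(\gamma)$ contains $\ell_0$ consecutive light edges, so $\PP(\mathsf B)\leq n^{-2}$ by \eqref{eq:light}. Together with \eqref{eq:inPi}, this gives
\[
\mathcal Q(T_n,\eta/2)\leq Cn^{-1/2}+C(\log n)^{2d}\,k^{-c_1\log k/\log N}.
\]
The right side is $n^{-c_1/(4d)+o(1)}$. An interval of length $n^{c_0/d}$ is covered by $Cn^{c_0/d}$ intervals of length $\eta/2$. The theorem follows with $c_0=c_1/16=2^{-30}$.\qed

\subsection{Proof of Thm.~\ref{graphs}}

We have $N>n$. By increasing $C$, we may assume that $n$ is large and that $\log N\leq(\log n)^2$. Choose $\eta>0$ so that
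\[
\theta_0:=F([r,r+2\eta))<\frac1{\Delta-1}.
\]
Represent $T(A,A')$ as in Sec.~\ref{sec:geo}. Let $\Pi$ consist of all self-avoiding paths between the two contracted vertices, with their first $n$ edges marked. Then $\gamma\in\Pi$ almost surely.

Put $\ell=\lfloor\sqrt n\rfloor$. The original graph has at most $2N(\Delta-1)^\ell$ self-avoiding paths with $\ell$ edges. If $\delta=\delta(F,\Delta)>0$ is small enough, then
\[
\PP(\mathsf B)\leq2N(\Delta-1)^\ell\binom\ell{\lfloor\delta\ell\rfloor}\theta_0^{(1-\delta)\ell}\leq2Ne^{-c\ell}\leq n^{-2}.
\]
Also $\theta\delta\ell\geq24\log N$ for large $n$. Prop.~\ref{prop:transfer} gives
\[
\mathcal Q\big(T(A,A'),\eta/2\big)\leq\frac3n+\frac{2^{28}}{\theta\delta}\,n^{-c_1\log n/\log N}.
\]
The second term is the larger one. Covering a unit interval by $\lceil2/\eta\rceil$ intervals of length $\eta/2$ completes the proof.\qed

\subsection{Proof of Thm.~\ref{sharp}}

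We use a bounded-degree version of the hierarchical lattices studied by Derrida and Griffiths \cite{DG}. Consider two operations on graphs with a left and a right terminal.
\begin{itemize}
\item A \emph{series step} takes two copies of the graph and identifies the right terminal of the first with the left terminal of the second.
\item A \emph{branching step} attaches a pendant edge at one terminal and makes its free end the new terminal. It then takes two copies of the result, and identifies their left terminals and their right terminals.
\end{itemize}
Fix an even integer $j\geq200$. A \emph{round} is a series step followed by $j$ branching steps, made alternately at the left and the right terminal. Start from a single edge and perform $k$ rounds.

After each pair of branching steps, the terminals have degrees $4$ and $2$. A terminal that receives a pendant edge then has degree at most $5$, and the junction in a series step has degree at most $6$. So all degrees are at most $6$. A series step doubles both the distance between the terminals and the number of edges. A branching step increases this distance, and multiplies the number of edges by at most $4$. Thus the final graph has at most $2^{3jk}$ vertices, and its terminals are at distance at least $2^k$.

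Let $T$ be the passage time between the terminals at any stage, with distribution function $G$ and density $g$. The two steps replace $T$ by $T_1+T_2$ and by $\min\{T_1+E_1,T_2+E_2\}$, respectively. Here the $T_i$ are copies of $T$, the $E_i$ are exponential with mean $1$, and all are independent. As recalled in the appendix, $g$ remains log-concave and positive on $(0,\infty)$. Put
\[
w(t)=\frac{G(t)(1-G(t))}{g(t)}\qquad\text{for }t>0.
\]
For a single edge, $w\leq1$. We claim that if $\sup w\leq\sigma$ before a round, where $\sigma\geq4$, then after the round
\begin{equation}\label{eq:round}
\sup w\leq\sigma':=\frac\sigma{1-48/j}.
\end{equation}

Fix $t>0$. Let $w_i$ and $G_i$ be the values at $t$ after the series step and $i$ branching steps, and suppose that $w_j>\sigma'$. Lem.~\ref{lem:branch} gives $w_{i+1}\leq\max\{w_i,4\}$, so $w_i>\sigma'>4$ for all $i\leq j$. Since $w_0>\sigma'$, Lem.~\ref{lem:series} implies that $G_0>e^{-j/12}$. Lem.~\ref{lem:branch} now gives
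\[
G_i\geq\min\{(6/5)^ie^{-j/12},3/4\}.
\]
In particular, $G_i\geq3/4$ for $i\geq j/2$. The same lemma then gives $w_{i+1}\leq(17/20)w_i$ for $j/2\leq i<j$. By Lem.~\ref{lem:series},
\[
w_j\leq(17/20)^{100}\cdot2e^8\sigma<\sigma,
\]
a contradiction. This proves \eqref{eq:round}.

After $k$ rounds, $\sup w\leq4e^{96k/j}$. The function $\ln(G/(1-G))$ has derivative $1/w$, and it maps $T$ to a standard logistic variable, whose variance is $\pi^2/3$. So $T$ is a $(\sup w)$-Lipschitz function of such a variable, and
\[
\Var T\leq\frac{16\pi^2}3\,e^{192k/j}.
\]

Given $n\geq2$ and $N\geq n^{1200}$, take $k=\lceil\log n\rceil\leq2\log n$. Let $j$ be the largest even integer with $3jk\leq\log N$. Then $j\geq200$ and $j\geq(\log N)/(4k)$. Hence $k/j\leq16(\log n)^2/\log N$, and the theorem follows.\qed

\appendix

\section{Lemmas on log-concave passage times}

Let $T$ be a positive random variable whose density $g$ is log-concave and positive on $(0,\infty)$, and let $G$ be its distribution function. By Pr\'ekopa's theorem \cite{Pr}, convolutions of log-concave densities are log-concave, and so are $G$ and $1-G$. Thus $g/G$ is nonincreasing and $g/(1-G)$ is nondecreasing. The minimum of two independent copies of $T$ has density $2g(1-G)$, which is again log-concave.

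As above, put $w=G(1-G)/g$. Let $T_1,T_2,T_3$ be copies of $T$, and let $E_1,E_2$ be exponential with mean $1$, all independent. The first lemma says that a sum loses little in the far lower tail.

\begin{lemma}\label{lem:series}
Suppose that $\sup w\leq\sigma$, and let $\hat g,\hat G,\hat w$ correspond to $T_1+T_2$. For all $t>0$,
\begin{equation}\label{eq:series}
\frac1{\hat w(t)}\geq\frac{\hat g(t)}{\hat G(t)}\geq\frac1\sigma\left(1-\frac4{\ln(1/\hat G(t))}\right).
\end{equation}
Moreover, $\sup\hat w\leq2e^8\sigma$.
\end{lemma}
\begin{proof}
The first inequality is immediate from the definition of $\hat w$. Fix $t$, and regard $\psi=G(v)G(t-v)$ as a function of $p=G(v)\in(0,1)$. Then
\[
\hat G(t)=\int_0^1\frac\psi p\,dp
\]
and
\[
\int G(v)^2g(t-v)\,dv=\PP(\max\{T_1,T_2\}+T_3\leq t)=2\int_0^1\psi\,dp.
\]
Since $g\geq(G-G^2)/\sigma$, it follows that
\[
\sigma\hat g(t)\geq\hat G(t)-2\int_0^1\psi\,dp.
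\]

As a function of $v$, $\psi$ is log-concave and symmetric about $t/2$. It is therefore nonincreasing in $p$ on $[p_0,1)$, where $p_0=G(t/2)$. Chebyshev's integral inequality gives
\[
\int_{p_0}^1\frac\psi p\,dp\geq\ln(1/p_0)\int_{p_0}^1\psi\,dp.
\]
The same inequality holds for the integrals over $(0,p_0]$, since $1/p\geq\ln(1/p_0)$ there. As $p_0^2\leq\hat G(t)$, we get
\[
\hat G(t)\geq\frac12\ln\big(1/\hat G(t)\big)\int_0^1\psi\,dp.
\]
This proves \eqref{eq:series}.

For the last claim, choose $t_0$ with $\hat G(t_0)=e^{-8}$. If $t\leq t_0$, then \eqref{eq:series} gives $\hat w(t)\leq2\sigma$. If $t\geq t_0$, then monotonicity of $\hat g/(1-\hat G)$ and \eqref{eq:series} give $\hat w(t)\leq1/\hat g(t_0)\leq2e^8\sigma$.
\end{proof}

The second lemma describes how branching repairs the loss outside the far tail.

\begin{lemma}\label{lem:branch}
Let $G^+,w^+$ correspond to $\min\{T_1+E_1,T_2+E_2\}$. At every $t>0$ we have $w^+\leq\max\{w,4\}$. At every $t$ where $w\geq4$ and $w^+\geq4$, we also have
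\[
w^+\leq(1-G/5)\,w\qquad\text{and}\qquad G^+\geq\min\{6G/5,3/4\}.
\]
\end{lemma}
\begin{proof}
Let $\tilde g,\tilde G,\tilde w$ correspond to $T_1+E_1$. Since $E_1$ is exponential, $\tilde g=G-\tilde G$. Since $g/G$ is nonincreasing,
\[
\tilde g(t)=\EE g(t-E_1)\geq\frac{g(t)}{G(t)}\,\EE G(t-E_1)=\frac{g(t)}{G(t)}\,\tilde G(t).
\]
Hence $\tilde w=(\tilde G/\tilde g)(1-G+\tilde g)\leq w+\tilde G$.

Taking the minimum of two copies gives $G^+=\tilde G(2-\tilde G)$ and $w^+=(1-\tilde G/2)\tilde w$. Therefore
\[
w^+\leq(1-\tilde G/2)\,w+\tilde G\leq(1-\tilde G/4)\max\{w,4\},
\]
which proves the first claim. If $w^+\geq4$, then $\tilde w\geq4$, so $\tilde g\leq\tilde G/4$ and $\tilde G\geq4G/5$. Substituting this into the last display and into the formula for $G^+$ proves the other two claims.
\end{proof}

\end{document}
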